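\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Generic Nonexistence of Regular Time-Periodic Solutions to Autonomous Semilinear Wave Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
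\maketitle

\begin{abstract}
By a theorem of Rabinowitz, a vibrating string with a monotone superlinear restoring force has a nontrivial classical time-periodic solution for every period which is a rational multiple of its length. We show that this theorem does not extend to all periods. For a generic $C^\infty$-smooth nonlinearity $f(x,u)$ close to $u^3$ and a generic period, zero is the only periodic solution of finite energy, of whatever size. In particular, for such nonlinearities there is no branch of finite energy periodic solutions along which the period varies, so the gaps in the families produced by small divisor methods cannot be filled.

The proof uses exact resonances with finitely many high modes in order to cancel, to a prescribed order, the nonlinear frequency shift of a still higher mode.
\end{abstract}

\section{Introduction}

The subject of this paper is the problem
\begin{equation}\label{eq}
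\begin{array}{l}
\de_t^2u-\de_x^2u+f(x,u)=0,\quad t\in\R,\ x\in(0,\pi),\\
u(t,0)=u(t,\pi)=0,\\
u(t+T,x)=u(t,x).
\end{array}
\end{equation}
Write $F(x,u):=\int_0^uf(x,y)\,dy$. Suppose that $f$ is $C^2$-smooth, strictly increasing in $u$ and of order $o(|u|)$ at zero, and that $F\le\vartheta uf$ for large $|u|$ with some $\vartheta<1/2$. Rabinowitz \cite{Rab} proved that then \eqref{eq} has a nontrivial classical solution whenever $T/\pi$ is rational (see also \cite{BCN} and the survey \cite{Bre}). Whether the same holds for every period has been a long-standing question. We answer it in the negative.

Let $\F$ be the set of all $f(x,u)=u^3(1+g(x,u))$ with
\begin{equation}\label{ass}
g\in C^\infty(\R^2),\quad g(x+2\pi,u)=g(-x,-u)=g(x,u),\quad \sup\,(|g|+|u\de_ug|)\le\tfrac1{10}.
\end{equation}
With the topology of locally uniform convergence of $g$ and all its derivatives, $\F$ is a complete separable metric space. All its elements satisfy the hypotheses of Rabinowitz. A continuous distributional solution to \eqref{eq} is said to have \emph{finite energy} if $\de_tu,\de_xu\in L^\infty(\R;L^2(0,\pi))$.

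\begin{theorem}\label{main}
For all $f$ in a residual subset of $\F$ the following holds.

(i) The set of all $T>0$ for which \eqref{eq} has a nontrivial solution of finite energy is meagre. Thus, for a residual set of periods, zero is the only solution of finite energy and, in particular, the only classical solution.

(ii) If $u_s$, $s\in[0,1]$, are nontrivial solutions of finite energy whose periods $T_s$ depend continuously on $s$, then $T_s$ is constant.
\end{theorem}

\begin{remark}
Kmit and Recke \cite{KR} proved that time-periodic solutions to autonomous 1D semilinear hyperbolic problems are smooth if they satisfy a non-resonance condition; see \cite{KR26} for the nonautonomous case. For wave equations that condition involves the derivatives of the nonlinearity with respect to $\de_tu$ and $\de_xu$, and it fails for every solution if $f=f(x,u)$. Their linear example shows that, without it, irregular solutions may exist beside the smooth ones. Theorem~\ref{main} shows that, for smooth nonlinear equations, nontrivial regular solutions may be absent altogether.
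\end{remark}

\begin{remark}
For irrational $T/\pi$, small regular solutions have been constructed for Cantor sets of periods. We mention Craig and Wayne \cite{CW} and, for nonlinearities with leading term $u^3$, Bambusi and Paleari \cite{BP}, Gentile, Mastropietro and Procesi \cite{GMP}, and Berti and Bolle \cite{BB}. These sets may have positive measure, which is compatible with being meagre. Theorem~\ref{main} shows that, in the class $\F$, no method can replace them by intervals.

Computations of Ficek and Maliborski \cite{FM1,FM2} suggest that for $f=u^3$ solutions exist for every period, but that they may be very large. Our theorem does not decide this particular case. It also makes no assertion about solutions of infinite energy.
\end{remark}

\begin{remark}\label{idea}
Let us describe the mechanism. If a high mode of frequency $k$ is in exact resonance with a periodic solution, then its amplitude $z$ is approximately a critical point of $R(|z|^2)-\delta\Re z$. Here $R(I)=R_2I^2+R_3I^3+\dots$ depends on the solution, but not on the mode. A $C^r$-small change of $f$ produces $\delta=k^{-r-1}$, while bounded energy means $|z|\le C/k$. If $R_2\neq0$, then $|z|\asymp\delta^{1/3}$, and the solution survives. If $R$ vanishes to high order, it does not. The main point is that such a degeneracy can be created by an arbitrarily small perturbation, with the help of other resonant modes.

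The coupling of modes through mean values, from which $R$ arises, appears for $f=u^3$ in \cite{BP,BB,FM2}. Passing from one rational frequency to a much finer one follows the pattern of \cite{AK}. In Section~\ref{rat} we prove analyticity by means of determining modes, as in \cite{HR}. There we also deduce transversality from the infinite rank of a derivative, an idea used in another context in \cite{We}.
\end{remark}

In Section~\ref{rat} we show that, for a dense set of data with rational periods, there are only finitely many solutions of a given symmetry type and bounded energy. In Section~\ref{near} we create exact resonances at nearby periods. In Section~\ref{removal} we use them to remove the solutions one by one. The Appendix contains a finite-dimensional lemma.

\section{Proofs for rational periods}\label{rat}

Put $\om:=2\pi/T$, rescale time, and extend $u$ oddly in $x$. Then \eqref{eq} becomes
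\[
Qu=f(x,u)\ \text{ on }\T^2=(\R/2\pi\Z)^2,\qquad Q:=-\om^2\de_t^2+\de_x^2 .
\]
This is the Euler--Lagrange equation of $\Phi(u):=\av{\frac12uQu-F(x,u)}$, where $\av{\cdot}$ denotes the mean value. Unknown functions are always odd in $x$. We write $\|\cdot\|$ for the $L^2$-norm and $A$ for the algebra of absolutely convergent Fourier series. Primes on nonlinearities denote derivatives in $u$. For rational $\om$, let $\Pi$ be the Fourier projection onto the frequencies $(k,j)$ with $\om^2k^2=j^2$.

Stationary solutions vanish because $uf>0$ for $u\ne0$. Hence it suffices to consider solutions of minimal period $2\pi$. Fix an integer $E\ge1$ and consider the solutions with
\[
\operatorname*{ess\,sup}_t\int_0^\pi\big((\de_tu)^2+(\de_xu)^2\big)dx\le E,\qquad
\|u(s+\cdot,\cdot)-u\|\ge\frac{|e^{is}-1|}E\ \text{ for all }s.
\]
We denote by $\K=\K(\om,f)$ one of two sets of such solutions. In the \emph{even case} it consists of those which are even in $t$. In the \emph{asymmetric case} it consists of those with $\|u(s-\cdot,\cdot)-u\|\ge1/E$ for all $s$. Up to a time shift, every finite energy solution of minimal period $2\pi$ lies in one of these countably many classes. From now on the class is fixed.

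The elements of $\K$ are bounded in $H^1\cap C^{1/2}$. Hence $\K$ is compact in $C(\T^2)$ and upper semicontinuous in $(\om,f)$. Fix $Y$ such that $|u|<Y-1$ for all of them. All perturbations of $f$ are tacitly multiplied by a fixed even cut-off function in $u$ which equals one for $|u|\le Y$. Perturbations supported in $(0,\pi)\times(\R\setminus\{0\})$ are extended by the symmetry in \eqref{ass}. We call $f$ \emph{polynomial} if, for $|u|\le Y$, it is a polynomial in $u$, $\cos x$ and $\sin x$. The functions $u$ and $u(s\pm\cdot,\cdot)$ are called \emph{equivalent}.

A \emph{slice} is a space $\V$ of functions defined by the vanishing of finitely many coefficients of the functions $\sin kt\sin jx$. A smooth critical point $u$ of $\Phi|_\V$ is \emph{nondegenerate} if the compression of $H:=Q-f'(x,u)$ to $\V$ has a bounded inverse $H^{-1}$ in $L^2$. Commuting with powers of $1-\de_t^2-\de_x^2$ shows that $H^{-1}$ is then bounded in every Sobolev space. Hence $u$ continues smoothly in $f$. It is also the only critical point in a uniform neighbourhood, since the difference of two critical points solves a linear equation whose potential is close to $f'(x,u)$.

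A point $(x,y)\in(0,\pi)\times(\R\setminus\{0\})$ is a \emph{leading point} of $u$ if $y$ is a regular value of $u(\cdot,x)$, if the maximum of $|\de_tu|$ over the preimage of $y$ is attained at exactly one point (at exactly one pair $\pm t$ in the even case), and if $\de_t^2u\neq0$ there. This property is open in $C^2$.

\begin{definition}\label{reg}
A pair $(\om,f)$ is \emph{regular of size} $J\ge0$ if $\om$ is rational, the inequality in \eqref{ass} is strict, and there are slices $\V_\nu$ and smooth nondegenerate critical points $u_\nu$ of $\Phi|_{\V_\nu}$, $1\le\nu\le J$, with $|u_\nu|<Y$ and the following properties.

(a) Each element of $\K$ is equivalent to some $u_\nu$. In the even case $u_\nu$ is even. In the asymmetric case $\V_\nu$ has codimension one and does not contain $\de_tu_\nu$.

(b) The functions $V_\nu:=f'(x,u_\nu)$ and their means $m_\nu$ satisfy $m_\nu\notin2\om\Z$ and
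\begin{equation}\label{hill}
\|\Pi V_\nu-m_\nu\|_A<m_\nu/2 .
\end{equation}

(c) The derivative of $(m_1,\dots,m_J)$ with respect to $f$ is surjective.

(d) Each $u_\nu$ has a leading point.
\end{definition}

Regularity persists under small changes of $f$. By (a), for all data close to a regular pair, each element of $\K$ is equivalent to a function in some $\V_\nu$ which is uniformly close to $u_\nu$. Theorem~\ref{main} will follow from the next two lemmas.

\begin{lemma}\label{dense}
The regular pairs are dense in $(0,\infty)\times\F$.
\end{lemma}

\begin{lemma}\label{kill}
Every neighbourhood of a regular pair of size $J\ge1$ contains a regular pair of size $J-1$.
\end{lemma}

\subsection{Fredholmness and analyticity}

For $u\in\K$ the function $V=f'(x,u)$ is bounded in $H^1$, locally uniformly in $f$, and $m=\av V\ge2\|u\|^2\ge2/E^2$. If $\om$ has denominator $q$, the Cauchy--Schwarz inequality gives $\|\Pi V-m\|_A\le C/q$. Hence \eqref{hill} holds on $\K$ if $q$ is large.

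\begin{lemma}\label{anal}
Let $\om$ be rational, $f$ polynomial, and $u$ a finite energy solution with $|u|<Y$ which satisfies \eqref{hill}. Then $H$ is Fredholm in $L^2$, and its compression to sufficiently high frequencies is invertible. The function $u$ is real analytic, and so is every $h\in L^2$ for which $Hh$ is a trigonometric polynomial.
\end{lemma}

\begin{proof}
Let $D:=(Q+\Pi)^{-1}$. The multiplier $D(1-\Pi)$ gains one derivative. Hence $(1-\Pi)u\in H^2\subset A$. Also $\Pi u\in A$, because $u\in H^1$. Both in $A$ and in $L^2$,
\[
DH=(1-\Pi)-\Pi V(1-\Pi)-\Pi(\Pi V)\Pi+\text{a compact operator},
\]
since a shift by a vector outside the two null lines maps only finitely many null frequencies to null frequencies. By \eqref{hill} the main part is triangular with invertible diagonal, also after compression to high frequencies. This proves the first assertion.

Choose a trigonometric polynomial which is close to $u$ in $A$ and has the same low modes. Near it, the high-frequency part of the equation $D(Qu-f(x,u))=0$ has a unique solution in $A$ with these low modes, by the contraction principle. The same argument works in the algebra with weight $e^{\sigma(|k|+|j|)}$ if $\sigma>0$ is small. Hence $u$ is analytic. The proof for $h$ is the same.
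\end{proof}

\subsection{The inverse branches of a solution}

For $a\in C_c^\infty((0,\pi)\times(\R\setminus\{0\}))$ and small $\sigma\in\R$ put
\[
\cT_{a,\sigma}(u):=\Big\langle\frac{a(x,u)^2}{\Delta}\Big\rangle,\qquad
\Delta:=(1+\sigma s_+)(1+\sigma s_-),\qquad s_\pm:=\de_xu\pm\om\de_tu .
\]

\begin{lemma}\label{branch}
Let $u_1,\dots,u_J$ be analytic, pairwise inequivalent solutions. Suppose that they are invariant under no nontrivial map $t\mapsto s\pm t$, except that in the even case they are even. Then:

(i) Each $u_\nu$ has a leading point.

(ii) The functions $(a,\sigma)\mapsto\cT_{a,\sigma}(u_\nu)$ are linearly independent.

(iii) Let $h$ be analytic, and even in the even case. If $d\cT_{a,\sigma}(u_\nu)h=0$ for all $a$ and $\sigma$, then $h\in\R\de_tu_\nu$.
\end{lemma}

\begin{proof}
Fix $\nu$ and a small disc in the range of $(t,x)\mapsto(x,u_\nu)$, with $0<x<\pi$ and $y\neq0$, which consists of regular values for all $J$ solutions. The preimages form finitely many analytic branches $t_i(x,y)$. In the even case we keep one branch from each symmetric pair. No two branches satisfy $t_l=\pm t_i+\mathrm{const}$, since by analyticity this would give a symmetry or an equivalence.

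(i) Suppose that $|\de_tu|$ agrees identically on two branches of $u=u_\nu$. Then $t_l=\pm t_i+\chi(x)$, and so $u(\pm t+\chi(x),x)=u(t,x)$ for all $t$. The flux $\int\de_tu\,\de_xu\,dt$ is independent of $x$ and vanishes at $x=0$. Computing it for both sides gives $\chi'\int(\de_tu)^2dt=0$. Hence $\chi$ is constant, which is impossible. As $\de_t^2u\not\equiv0$, almost every point of the disc is leading.

(ii), (iii) As functions of $(x,y)$, the slopes $s_\pm$ on each branch satisfy
\[
\de_xs_\pm+s_\mp\de_ys_\pm=f(x,y).
\]
Since $f'\ne0$, we have $\de_ys_\pm\not\equiv0$. Thus, if two branches have one slope in common identically, they have both in common. Then $\nabla t_l=\pm\nabla t_i$, which is impossible. Hence, on a smaller disc, all slopes are distinct and nonzero.

For $a$ supported there, $\cT_{a,\sigma}(u)$ is a constant multiple of
\[
\iint a^2\sum_{\text{branches of }u}\frac{dx\,dy}{|s_+-s_-|(1+\sigma s_+)(1+\sigma s_-)} .
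\]
The sum is a rational function of $\sigma$. Its poles show that $u_\nu$ cannot occur in a linear relation, which proves (ii). In (iii) the variation of this sum vanishes. Its double poles show that the variations of $s_\pm$, and hence of $\nabla t_i$, vanish. So the variation $-h/\de_tu_\nu$ of $t_i$ is constant, and (iii) follows by analyticity.
\end{proof}

\subsection{Proof of Lemma \ref{dense}}

In a given open set choose $(\om,f_0)$ such that $\om$ is rational with a large denominator and $f_0$ is polynomial, with strict inequality in \eqref{ass}.

\emph{Nondegeneracy.} Let $u\in\K(\om,f_0)$. In the even case let $\V$ be the space of even functions. In the asymmetric case shift $u$ in time so that it lies in a slice $\V$ of codimension one with $\de_tu\notin\V$. Let $Z$ be the kernel of the compression of $H$ to $\V$, and $d:=\dim Z$. Lyapunov--Schmidt reduction gives a smooth function $\varphi(f,z)$, $z\in Z$, whose critical points describe all critical points of $\Phi|_\V$ uniformly close to $u$. Its second derivative in $f$ is
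\[
\de_f^2\varphi[g,\tilde g]=-\av{g(x,u)\,G\tilde g(x,u)} .
\]
Here $u=u(f,z)$, and $G$ inverts $H$ on the orthogonal complement of $Z$ in $\V$.

Take $g_L:=a(x,u)\cos L(x+\sigma u)$. For small $\sigma$ the phase $x+\sigma u(t,x)$ is noncharacteristic, because $\Delta>0$. Hence, modulo $O(L^{-\infty})$, the function $Gg_L$ has an asymptotic expansion
\begin{equation}\label{wkb}
\Re\Big(e^{iL(x+\sigma u)}\sum_{l\ge2}L^{-l}a_l\Big),\qquad a_2=-a/\Delta,
\end{equation}
which can be differentiated in $z$. By nonstationary phase, for positive integers $i,l$,
\[
L^2\de_f^2\varphi[g_{iL},g_{lL}]\to\frac{\delta_{il}}{2i^2}\,\cT_{a,\sigma}(u)\quad\text{in $C^1$ with respect to $z$.}
\]
Lemmas \ref{anal} and \ref{branch}(iii) now show that, for each unit vector $h\in Z$, the bilinear form $\de_h\de_f^2\varphi(f_0,0)$ has infinite rank. By density this remains true on polynomial perturbations.

Call $(f,z,h)$ bad if $\de_h\de_f\varphi(f,z)=0$. Locally, the bad triples satisfy $2d$ equations whose differentials in $f$ are independent, whereas $(z,h)$ has only $2d-1$ dimensions. By compactness, finitely many such neighbourhoods suffice for all $u\in\K$ and all $h$. Hence, in a suitable finite-dimensional affine space of polynomial nonlinearities, almost every $f_1$ near $f_0$ has no bad triple. This means that $\de_f\nabla_z\varphi(f_1,z)$ is surjective for all relevant $z$.

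Sard's theorem then gives a polynomial $f_2$ near $f_1$ for which all these critical points are nondegenerate. By compactness there are finitely many equivalence classes in $\K(\om,f_2)$, with representatives $u_\nu$. In the even case we add to $\V$ the odd functions of sufficiently high frequency. By Lemma~\ref{anal} this gives a slice on which $u_\nu$ is still nondegenerate.

\emph{Independence of the means.} Choose a polynomial $f$ near $f_2$ at which the rank of $d(m_1,\dots,m_J)$ is locally maximal. The continued solutions satisfy the hypotheses of Lemma~\ref{branch}. Suppose that $\sum c_\nu dm_\nu=0$. Since the rank is locally constant, $\sum c_\nu d^2m_\nu$ vanishes on the common kernel of the $dm_\nu$. We have $dm_\nu[g_L]=O(L^{-\infty})$, so $g_L$ is that close to the kernel.

The first variation $\dot u$ of $u_\nu$ in the direction $g_L$ is given by \eqref{wkb}. The second variation is $H^{-1}(2g_L'\dot u+f''\dot u^2)=O(1/L)$. Therefore
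\[
d^2m_\nu[g_L,g_L]=2\av{g_L''\dot u}+o(1)\to\sigma^2\cT_{a,\sigma}(u_\nu),
\]
and Lemma~\ref{branch}(ii) gives $c_\nu=0$. This proves (c), and Lemma~\ref{branch}(i) gives (d). A last small perturbation achieves $m_\nu\notin2\om\Z$.\qed

\section{Proofs for nearby periods}\label{near}

In this section we fix a regular pair $(\om_0,f_0)$ of size $J\ge1$ and integers $n\ge1$ and $r\ge10$. We put $M:=r+1$ and $\lambda:=m_1$. The aim is to bring $n$ high modes into resonance with $u_1$ and to keep the other solutions away from resonance, by a perturbation which is small in $C^r$.

The construction depends on a parameter $K\to\infty$, and constants $c,C>0$ are independent of $K$. A quantity is \emph{tame} if it is $O(K^C)$ for some $C$, and \emph{negligible} if it is $O(K^{-C})$ for every $C$.

\subsection{Choice of the period}

Write $\om_0=p_0/q_0$ in lowest terms. Starting from $w_0=(q_0,p_0)$, we define integer vectors $v_i=(k_i,j_i)$ and $w_{i+1}=(q_{i+1},p_{i+1})$, $0\le i\le n$, by
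\[
k_ip_i-j_iq_i=1,\qquad w_{i+1}=N_iv_i+A_iw_i .
\]
Here $k_0\asymp K$, $N_0=1$, $A_0=0$, and for $i\ge1$
\begin{equation}\label{scales}
N_i\asymp k_{i-1}^{r+2},\qquad k_i\asymp N_i^{100},\qquad A_i\text{ is prime},\qquad A_i\nmid N_i,\qquad N_i\nmid A_i^2-1 .
\end{equation}
The ratio $A_i/N_i$ can be prescribed up to $O(1/N_i)$. Indeed, choose $A_i$ first. Three consecutive integers of order $A_i$ cannot all divide $A_i^2-1$, so any seven consecutive integers of this order contain an admissible $N_i$. The ratios will be chosen later, always with $2\om_0A_i/N_i\to\lambda$.

The vectors $w_i$ are primitive, and the numbers $\om_i:=p_i/q_i$ decrease, with $\om_i-\om_{i+1}=N_i/(q_iq_{i+1})$. The new frequency is $\om:=\om_{n+1}$. For $e=(k,j)$ put $\xi(e):=\om k+j$ and $\eta(e):=\om k-j$. The symbol of $Q$ is $Q(e)=\xi(e)\eta(e)$.

\begin{lemma}\label{sites}
For each $B>0$ there is $C$ such that every $e\in\Z^2$ with $|Q(e)|\le B$ and $|\xi(e)|\ge C$ is of one of two types. Either $e\in\Z w_i$ for some $i\le n+1$, and then $Q(e)\le0$. Or $e=av_i+bw_i$ with $i\le n$, $a\ne0$ and $|a|+|b|\le CN_i$. All vectors of the latter form satisfy
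\begin{equation}\label{values}
Q(e)=\frac{2\om}{N_i}\,a(aA_i-bN_i)+O(k_i^{-1/2}).
\end{equation}
\end{lemma}

\begin{proof}
We have $\eta(w_{n+1})=0$ and, for $i\le n$,
\[
\eta(w_i)=-k_i^{-1}(1+O(q_i/k_i)),\qquad N_i\eta(v_i)=\eta(w_{i+1})-A_i\eta(w_i).
\]
Together with $\xi=2\om k-\eta$ this gives \eqref{values} and $Q(w_i)\le0$.

Next, $2\om|\det(e,e')|=|\xi(e)\eta(e')-\eta(e)\xi(e')|$. Hence $|\det(e,w_i)|<1$ if $Cq_i\le|\xi(e)|\le k_i/C$, where $k_{n+1}:=\infty$. In the remaining ranges $k_i/C\le|\xi(e)|\le Cq_{i+1}$, the same identity bounds $|a|=|\det(e,w_i)|$ and $|b|=|\det(e,v_i)|$ by $CN_i$.
\end{proof}

We shall also use that
\begin{equation}\label{low}
|\eta(k,j)|\ge c/K\quad\text{if }(k,j)\neq0\text{ and }|k|\le K^{1/2}.
\end{equation}
On $\Z w_0$ this follows from the formula for $\eta(w_0)$. Elsewhere it follows from $|\om_0k-j|\ge1/q_0$.

\subsection{Linear estimates}

Fix $\nu$. For $1\le i\le n$ let $\cS_i$ consist of the vectors $av_i+bw_i$ with
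\[
|2\om_0a(aA_i-bN_i)/N_i-m_\nu|<m_\nu/2
\]
and of their images under $j\mapsto-j$. Let $\Pi_i$ be the corresponding Fourier projection. Let $P$ be the orthogonal projection onto the functions in $\V_\nu$ without frequencies in $\bigcup\cS_i$. Put $\Lambda:=1+|Q|$.

\begin{lemma}\label{lin}
For large $K$ and $h=Ph$ we have $\|\Lambda h\|\le C\|P(Q-V_\nu)h\|$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence $K\to\infty$ with $\|h\|=1$ and $P(Q-V_\nu)h\to0$. Then $\|Qh\|\le C$, and $h\rightharpoonup0$ by the nondegeneracy of $u_\nu$. Thus, up to an arbitrarily small error, $h$ is carried by frequencies $e'$ with $|e'|\to\infty$ and $Q(e')$ bounded. By symmetry it suffices to show that the part $h^+$ with $|\xi|>|\eta|$ tends to zero.

For such $e'$ and fixed $e\notin\Z w_0$ we have $|Q(e'\pm e)|\to\infty$. Therefore
\[
\Lambda^{-1}(Q-\bar V)h^+\to0\quad\text{outside }\textstyle\bigcup\cS_i,
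\]
where $\bar V$ is the part of $V_\nu$ with frequencies in $\Z w_0$. It is a function of $\vartheta=w_0\cdot(t,x)$ with mean $m_\nu$, and it is positive by \eqref{hill}. The operator $Q-\bar V$ preserves each coset $aw_1+\Z w_0$.

On the coset $a=0$ we have $Q\le0$, so this part of $h^+$ tends to zero.

For fixed $a\ne0$, Lemma~\ref{sites} shows that the corresponding part of $h^+$, shifted in frequency by $-aw_1$, is precompact. Its limits are periodic solutions to $2i\om_0a\,\de_\vartheta\psi=\bar V\psi$. They vanish because $m_\nu\notin2\om_0\Z$.

Finally, if $|a|\to\infty$, then $|\xi(e')|/K\to\infty$. Hence $|Q(e'+bw_0)|\to\infty$ for fixed $b\neq0$, and $\bar V$ may be replaced by $m_\nu$. By Lemma~\ref{sites}, $|Q-m_\nu|\ge m_\nu/3$ at these frequencies outside $\bigcup\cS_i$. So $h^+\to0$, a contradiction.
\end{proof}

Let $f_\theta$ be a fixed finite-dimensional affine family through $f_0$. We consider
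\begin{equation}\label{family}
f=f_\theta+\sum_{i=1}^n\beta_i\cos(2j_ix)\,u^3,\qquad|\theta|\le c,\quad|\beta_i|\le k_i^{-r-1}.
\end{equation}
The following statements are uniform in these parameters.

Lemma~\ref{lin} extends to $H^8$ by commutation. Hence $P(Qu-f(x,u))=0$ has a solution $u^0=Pu^0$ which converges in $H^8$ to the continuation of $u_\nu$ to $f_\theta$. From now on
\[
V:=f'(x,u^0),\qquad\tilde m_\nu:=\av V,\qquad H:=Q-V,\qquad G:=(PHP)^{-1}P .
\]
All $u$-derivatives of $f$ are bounded in $C^r$. Differentiating the equation therefore shows that all $t$-derivatives of $u^0$ are bounded in $H^6$ and that all Sobolev norms of $u^0$ are tame.

Consequently, the iterated commutators of $G$ with any number of operators $\de_t$ and at most four operators $|\de_x|$ are bounded in $L^2$. (Note that $[\de_t,P]$ involves only a fixed finite set of frequencies.) So the matrix of $G$ in the basis $e^{ikt}\sin jx$ is bounded by
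\begin{equation}\label{decay}
C_l(1+|k-k'|)^{-l}(1+|j-j'|)^{-4}\quad\text{for every }l .
\end{equation}
Moreover,
\begin{equation}\label{coupl}
\|\Pi_i(V-\tilde m_\nu)h\|\le Ck_i^{-1/2}\|\Lambda h\| .
\end{equation}
Indeed, the Fourier coefficients of $V$ with $|k|>K^{1/2}$ or $|j|>k_i^{1/2}$ have absolute sum $O(1/k_i)$. By \eqref{low}, the other nonzero frequencies of $V$ connect $\cS_i$ only with frequencies where $|Q|\ge ck_i/K$.

\subsection{The reduced function}

We introduce auxiliary parameters $\mu=(\mu_1,\dots,\mu_M)$ and replace $F$ by
\[
F_\mu:=F+\sum_{l=1}^M\frac{\mu_l}{(2l)!}\,\de_u^{2l}F .
\]
Let $\Phi_\mu$ be the corresponding functional. For $\nu=1$ we call $(\pm k_i,\pm j_i)$, $1\le i\le n$, the \emph{resonant frequencies}, and we put
\[
\zeta(z):=\sum_{i=1}^n(z_ie^{ik_it}+\bar z_ie^{-ik_it})\sin j_ix,\qquad z\in\C^n .
\]
For $\nu\ge2$ there are no resonant frequencies and no variables $z$. We give $z_i$ and $\bar z_i$ the weight $1$, and $\mu_l$ the weight $2l$.

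Let $U=\zeta(z)+PU$ be the formal power series in $z,\bar z,\mu$ with constant term $u^0$ which solves $P(QU-F_\mu'(x,U))=0$. Put $\phi(z,\mu):=\Phi_\mu(U)$. Then $\nabla_z\phi$ is the resonant component of $QU-F'_\mu(x,U)$. A small term $\Gamma$ added to $F$ changes $\phi$, to first order, by
\begin{equation}\label{var}
-\av{\Gamma_\mu(x,U)} .
\end{equation}
The coefficient of $\mu_1$ in $\phi$ is $-\tilde m_\nu/2$. We denote the coefficient of $|z_i|^2$ by $d_i/2$. By \eqref{coupl},
\begin{equation}\label{det}
d_i=Q(v_i)-\tilde m_1+O(k_i^{-1/2}).
\end{equation}

A monomial $z^\alpha\bar z^{\alpha'}\mu^l$ is assigned the \emph{time frequency} $\tau:=\sum(\alpha_i-\alpha_i')k_i$. A function $w$ is \emph{localized at} $\tau$ if $\|(\de_t-i\tau)^lw\|_A\le C_l$ for all $l\ge0$.

\begin{lemma}\label{taylor}
(i) Each coefficient of $U$ and of $QU-F_\mu'(x,U)$ is localized at the time frequency of its monomial. Its part on the non-resonant frequencies in $\bigcup\cS_i$ is negligible. The coefficients of $\phi$ with $\tau\neq0$ are negligible.

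(ii) The coefficients of $\phi$ converge to those of the formal critical value of
\begin{equation}\label{aver}
\tfrac12\av{uQu}+\lambda\sum_i\av{(\de_\vartheta W_i)^2}-\Big\langle F_\mu\Big(x,u+\sum_i\big(W_i(\vartheta_i)-W_i(\vartheta_i')\big)\Big)\Big\rangle .
\end{equation}
Here the data are $(\om_0,f_\theta)$, and the last mean is also taken over independent angles $\vartheta_i,\vartheta'_i$. The unknowns are $u\in\V_\nu$ and the harmonics of order at least two of $W_i=|z_i|\sin\vartheta+\dots$
\end{lemma}

\begin{proof}
(i) Apart from $\zeta$ and $u^0$, each coefficient of $U$ is obtained by applying $G$ to a sum of products of earlier coefficients and functions $\de_u^lf(x,u^0)$. Time frequencies add under multiplication, and $G$ preserves localization by \eqref{decay}. This gives the first and the last assertion.

For $av_i+bw_i\in\cS_i$, the number $ak_i+bq_i$ is at distance at least $cK$ from $\tau$ unless $b=0$ and $\tau\neq0$. This follows from \eqref{scales} and $q_i\asymp N_{i-1}k_{i-1}$. In the exceptional case $\nu=1$, and the definition of $\cS_i$ forces $a=\pm1$.

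(ii) Put $\vartheta_i=k_it+j_ix$ and $\vartheta'_i=k_it-j_ix$. Consider the $x$-odd part $\psi$ of a fixed exponential with phase $e\cdot(t,x)+\sum(l_i\vartheta_i+l_i'\vartheta_i')$. There are three cases.

If at least two of the entries $e,l_i,l_i'$ are nonzero, then $|Q|\to\infty$ at its frequency. This follows from \eqref{low}, $\eta(v_i)\asymp1/k_i$ and \eqref{scales}. Hence $G\psi=Q^{-1}\psi+GVQ^{-1}\psi\to0$ in $A$.

If only $e$ is nonzero, then $G\psi$ converges in $A$ to the solution of the linearized equation at $(\om_0,f_\theta)$.

If only one entry $l$ among the $l_i,l'_i$ is nonzero, then $G\psi=0$ for $|l|=1$. For $|l|\ge2$ the first case gives $G\psi=(l^2\lambda-\tilde m_1)^{-1}\psi+o(1)$.

The limits are exactly the rules for solving the linearized Euler--Lagrange equations of \eqref{aver}, where the phases of the $z_i$ can be removed by shifting the angles. By induction, each coefficient of $U$ is, up to $o(1)$ in $A$, the corresponding coefficient of the formal critical point of \eqref{aver}. The coefficients of $\nabla\phi$ are means of products of these coefficients, so they converge as well.
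\end{proof}

Let $\cA(\mu)$ be the critical value of $\Phi_\mu|_{\V_1}$ near $u_1$, for the data $(\om_0,f_\theta)$. For $n=1$, $\mu=0$ and $I=|z_1|^2$, the critical value of \eqref{aver} agrees up to order $I^M$ with that of
\begin{equation}\label{resp}
\lambda\av{(\de_\vartheta W)^2}+\cA(\mu(W)),\qquad\mu_l(W):=\av{(W(\vartheta)-W(\vartheta'))^{2l}} .
\end{equation}
We write it as $R(I)=\sum R_lI^l$ and call it the \emph{response} of $u_1$. It is defined for every regular pair and every $\lambda$ near $m_1$.

With all derivatives of $f$ and the operator $H$ taken at $u_1$, put
\[
\gamma:=\tfrac1{32}\av{f'''},\qquad\kappa:=-\tfrac18\av{f'''+f''H^{-1}f''}.
\]
Up to weight four,
\[
\cA(\mu)=\cA(0)-\tfrac12m_1\mu_1-\tfrac1{24}\av{f'''}\mu_2-\tfrac18\av{f''H^{-1}f''}\mu_1^2 .
\]
The second and fourth moments of $\sqrt I(\sin\vartheta-\sin\vartheta')$ are $I$ and $\frac94I^2$, and higher harmonics do not contribute at weight four. Hence $R_2=\gamma+\kappa$, and the terms of weight four in the limit of $\phi$ are
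\begin{equation}\label{four}
\phi_4(z,\mu_1)-\tfrac43\gamma\big(\mu_2-\tfrac94\mu_1^2\big),\qquad
\phi_4(z,I):=\gamma\Big(\sum|z_i|^4+I^2\Big)+\kappa(|z|^2+I)^2 .
\end{equation}

\subsection{Exact resonance}

We say that the data are \emph{tuned} if $\theta\to0$, all $d_i$ vanish and, for every $\nu$ and $i$,
\begin{equation}\label{margin}
|Q(e)-\tilde m_\nu|\ge c/N_i\quad\text{for all non-resonant }e\in\cS_i .
\end{equation}
By \eqref{scales}, the equation $a(aA_i-bN_i)=A_i$ has only the solutions $(\pm1,0)$. So for $\nu=1$ condition \eqref{margin} follows from $d_i=0$, by \eqref{values} and \eqref{det}. For $\nu\ge2$ it holds if $\tilde m_\nu$ is within $o(1/N_i)$ of $\frac{2\om}{N_i}(\Z+\frac12)$.

\begin{lemma}\label{tune}
Suppose that $\theta\in\R^J$ and that $\de_\theta(m_1,\dots,m_J)$ is invertible at $\theta=0$. Then the numbers $A_i$, $N_i$, $\theta$ and $\beta_i$ can be chosen so that the data are tuned.
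\end{lemma}

\begin{proof}
By \eqref{var} and the proof of Lemma~\ref{taylor}(ii), as $\theta\to0$ and $K\to\infty$,
\begin{equation}\label{jac}
\de_\theta\tilde m_\nu\to\de_\theta m_\nu,\quad\de_\theta d_i\to-\de_\theta m_1,\quad
\de_{\beta_l}\tilde m_\nu\to0,\quad\de_{\beta_l}d_i\to\tfrac32\av{u_1^2}\delta_{il}.
\end{equation}
We perform the construction with $i=1,\dots,n$ in place of $n$. At stage $i$ we keep $\beta_i=0$ and use $\theta,\beta_1,\dots,\beta_{i-1}$ to achieve
\[
d_1=\dots=d_i=0,\qquad\tilde m_\nu\in\frac{2\om_{i+1}}{N_i}\Big(\Z+\frac12\Big)\quad\text{for }\nu\ge2 .
\]
By \eqref{jac} the Jacobian of this system tends to an invertible matrix. At stage one the initial error is $o(1)$, so the system has a solution $\theta=o(1)$.

For $i\ge2$ choose $2\om_iA_i/N_i=\tilde m_1+O(1/N_i)$, with the value $\tilde m_1$ from stage $i-1$. Between the two stages $\om$ changes by $O(1/k_i)$, and $P$ changes only at frequencies larger than $k_i/2$. The old coefficients of $U$ of degree at most one in $z$ are $O(k_{i-1}^4)$ in $H^4$. So they solve the new equations up to $O(k_{i-1}^4/k_i)$ in $H^2$. By Lemma~\ref{lin}, the numbers $\tilde m_\nu$ and $d_1,\dots,d_{i-1}$ change by at most this order. Also $d_i=O(1/N_i)$ by \eqref{det}.

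Hence the system is solved by a change of the parameters of order $1/N_i$. This respects the bounds in \eqref{family} and preserves \eqref{margin} at the earlier levels.
\end{proof}

Let the data be tuned. Let $P'$ be the orthogonal projection onto the functions in $\V_\nu$ without resonant frequencies. For $h=P'h$, Lemma~\ref{lin} gives $\|\Lambda h\|\le C\|PHh\|+C\sum\|\Pi_lh\|$. From \eqref{coupl} and \eqref{margin} we get
\[
\|\Pi_lh\|\le CN_l\big(\|P'Hh\|+k_l^{-1/2}\|\Lambda h\|\big).
\]
Therefore
\begin{equation}\label{star}
\|\Lambda h\|\le CN_i\|P'Hh\|+C\sum_{l>i}\|\Pi_lh\|,\qquad0\le i\le n .
\end{equation}
In particular, $P'HP'$ has a tame inverse in every Sobolev space.

Now add to $f$ a perturbation $g=\sum\sigma_lg_l$, where the number of terms is fixed and all $C^s$-norms of the $g_l$ are tame. For $|z|+|\mu|+|\sigma|\le K^{-C}$ the $P'$-component of the equation has a solution $U^*(z,\mu,\sigma)$ with resonant part $\zeta(z)$. Its derivatives are tame, and so are those of the reduced function $\phi^*:=\Phi_\mu(U^*)$. By Lemma~\ref{taylor}(i) and interpolation, the Taylor coefficients of $U^*$ and $\phi^*$ at $\sigma=0$ differ negligibly from those of $U$ and $\phi$.

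The next lemma shows that this reduction captures all of $\K$.

\begin{lemma}\label{loc}
Let $\delta:=K^{-C'}$ with $C'$ large, and let $|\sigma|+\|g\|_{C^1}\le\delta$. If $\nu=1$, suppose that the form $\phi_4(\cdot,0)$ is definite. Let $u\in\K(\om,f+g)\cap\V_\nu$ tend to $u_\nu$ uniformly. Then $u=U^*(z,0,\sigma)$ with $|z|^3\le CN_n\delta$.
\end{lemma}

\begin{proof}
Let $\zeta(z)$ be the resonant part of $u$. Let $U_3$ be the Taylor polynomial of degree three of $U(z,0)$, and put $h:=u-U_3$. The energy bound gives $|z|\le C/k_1$ and $\|\Pi_lh\|\le C/k_l$. By Lemma~\ref{taylor}(i),
\begin{equation}\label{err}
\|P'Hh\|\le C(|z|^4+\delta)+C(|z|+\|h\|_\infty)\|h\| .
\end{equation}
So \eqref{star} with $i=0$ yields $\|h\|\le C/k_1$.

Suppose that $|z|+\|h\|\le Ck_i^{-1/3}$ for some $i\ge1$. Since $u-u^0$ is bounded in $C^{1/2}$, we have $\|u-u^0\|_\infty\le C\|u-u^0\|^{1/3}$. Hence $\|h\|_\infty\le Ck_i^{-1/9}=o(1/N_i)$, and \eqref{star} and \eqref{err} give
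\[
\|h\|\le CN_i(|z|^4+\delta)+C/k_{i+1}.
\]
The terms of $\phi(z,0)$ of degrees one to three are negligible, and its quartic part is definite. So the resonant component of the equation gives $|z|^3\le C(|z|^4+\delta+\|h\|)$. As $N_i|z|\to0$, we obtain
\[
|z|^3+\|h\|\le C(N_i\delta+1/k_{i+1}).
\]
By induction $|z|^3+\|h\|\le CN_n\delta$. Thus both $u$ and $U^*(z,0,\sigma)$ are uniformly within $o(1/N_n)$ of $u^0$. Applying \eqref{star} with $i=n$ to their difference shows that they coincide.
\end{proof}

\subsection{Perturbation of the terms of low weight}

Let the data be tuned as in Lemma~\ref{tune}. Let $\mathcal J(\sigma)$ consist of the terms of weights one to three of $\phi^*$ for $\nu=1$, together with the means $\av{(f+g)'(x,U^*(0,\sigma))}$ for $\nu\ge2$. The first entry ranges over real-valued polynomials. In the even case, by symmetry, it ranges over those with real coefficients.

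\begin{lemma}\label{control}
The functions $g_l$ can be chosen so that $d\mathcal J(0)$ has a tame right inverse.
\end{lemma}

\begin{proof}
We order the coefficients by $|\tau|$, counting the means among those with $\tau=0$. We shall make $d\mathcal J(0)$ block triangular up to negligible terms. All its entries are tame, so it is then enough to invert the diagonal blocks.

The monomials with $\tau=0$ are $\mu_1$ and $|z_i|^2$. For them and for the means we use the directions $\theta$ and $\beta$. This block is uniformly invertible by \eqref{jac}. By \eqref{var} and Lemma~\ref{taylor}(i), these directions have a negligible effect on the coefficients with $\tau\neq0$.

Near a leading point of $u_1$, let $t_*(x,y)$ be the inverse branch of $u^0$ with the largest $|\de_tu^0|$. Let $\Omega\subset\T^2$ be the corresponding piece of the preimage. Then $t_*(x,u^0)=t$ on $\Omega$. On the other pieces, apart from the mirror image of $\Omega$ in the even case,
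\begin{equation}\label{slow}
c\le|\de_t[t_*(x,u^0)]|\le1-c .
\end{equation}
Since $\de_tu_1$ is not constant on $\Omega$, there are real $a_1,a_2,a_3$ supported near the leading point such that
\[
\int_\Omega a_p(x,u_1)(\de_tu_1)^{-p'}=\delta_{pp'},\qquad1\le p,p'\le3 .
\]
For each monomial $z^\alpha\bar z^{\alpha'}\mu_1^l$ of weight $p\le3$ with $\tau>0$, we perturb $F$ by the real and imaginary parts of
\[
\Gamma(x,u):=a_p(x,u)\exp\big(-i\tau t_*(x,u)-i\chi x\big),\qquad\chi:=\sum(\alpha_i+\alpha_i')j_i .
\]
Consider its effect \eqref{var} on a monomial with exponents $\tilde\alpha,\tilde\alpha'$, weight $\tilde p$ and time frequency $\tilde\tau$. We integrate by parts in $t$, using localization and \eqref{slow}. The effect is negligible if $|\tilde\tau|>\tau$. If $|\tilde\tau|=\tau$, only $\Omega$ and its mirror image contribute, and $\Omega$ contributes only if $\tilde\tau=\tau$.

In the last case divide the contribution of $\Omega$ by $\tau^{\tilde p}$. Only the term in which $\tilde p$ derivatives fall on the exponential survives in the limit. The linear part of $U$ in $z$ is $\zeta+o(|z|)$. So the limit is a nonzero constant times
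\[
\delta_{p\tilde p}\Big\langle e^{-i\chi x}\prod_i(\sin j_ix)^{\tilde\alpha_i+\tilde\alpha_i'}\Big\rangle .
\]
This is nonzero for the original monomial, and it vanishes unless $\tilde\alpha+\tilde\alpha'\ge\alpha+\alpha'$ componentwise. Thus the normalized block tends to an invertible triangular matrix. Taking complex linear combinations and then real parts, we can prescribe the contribution of $\Omega$ to all coefficients with time frequency $\tau$. In the even case the mirror image adds the complex conjugate, so all real values are attained.
\end{proof}

\section{Removal of a solution}\label{removal}

We fix a neighbourhood of a regular pair of size $J\ge1$. We choose $r\ge10$ so that all perturbations which are sufficiently small in $C^r$ stay in it. Lemma~\ref{kill} will be proved by finitely many such perturbations.

\subsection{Changing the response}

\begin{lemma}\label{gadget}
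Let $(\om_0,f_0)$ be regular of size $J$, and let $\phi_4(\cdot,0)$ be definite on $\C^n$. Let $p_w(z,I)$ be real-valued polynomials in $z,\bar z,I$ with real coefficients, whose terms have weights one to three, where $I$ has weight two. Suppose that they depend smoothly on $w$ in a compact ball, and that $\phi_4(\cdot,0)+p_w(\cdot,0)$ has exactly one critical point, which is nondegenerate. For small $I$ let $\rho_w(I)$ be the corresponding critical value of $\phi_4+p_w$.

Then there are numbers $\eps\to0$ and smooth families of regular pairs $(\om,f_{w,s})$ of size $J$, with $s\in\R^J$, $|s|\le1$, which have the following properties. They tend to $(\om_0,f_0)$ in $\R\times C^r$, and the functions $u_\nu$ converge in $C^2$. The derivatives $\eps^{-2}\de_wm_\nu$ are bounded, and $\eps^{-2}\de_s(m_1,\dots,m_J)$ tends to the identity. Finally,
\begin{equation}\label{newR}
\eps^{2l-4}R_l\to\rho_w^{(l)}(0)/l!,\qquad2\le l\le M,
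\end{equation}
in $C^1$ with respect to $(w,s)$, uniformly for $\lambda$ near $m_1$.
\end{lemma}

\begin{proof}
Tune the data by Lemma~\ref{tune}. Let $\eps:=K^{-C'}$, where $C'$ is large compared with the finitely many exponents in the tame bounds used below. Up to negligible terms,
\[
\mathcal J(0)=(-\tfrac12\tilde m_1\mu_1,\tilde m_2,\dots,\tilde m_J).
\]
By Lemma~\ref{control} and the inverse function theorem there is $\sigma(w,s)$, of order $K^C\eps$ in $C^1$, such that
\[
\mathcal J(\sigma)=\Big(\eps^4p_w\Big(\frac z\eps,\frac{\mu_1}{\eps^2}\Big)-\tfrac12(\tilde m_1+\eps^2s_1)\mu_1,\ \tilde m_2+\eps^2s_2,\ \dots,\ \tilde m_J+\eps^2s_J\Big).
\]
This defines $f_{w,s}$. The terms of weight four of $\phi^*$ still tend to \eqref{four}, and the higher derivatives are tame. Hence
\[
\eps^{-4}\Big(\phi^*(\eps z,\eps^2\mu_1,\eps^4\mu_2,\dots)-\phi^*(0,0)+\tfrac12\eps^2\tilde m_1\mu_1\Big)
\]
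converges to
\begin{equation}\label{limit}
(\phi_4+p_w)(z,\mu_1)-\tfrac12s_1\mu_1-\tfrac43\gamma\big(\mu_2-\tfrac94\mu_1^2\big).
\end{equation}
The convergence is locally uniform, with $M+2$ derivatives in $(z,\mu)$ and one further derivative in $(w,s)$.

Apply Lemma~\ref{loc} with $\delta=K^C\eps$. The elements of $\K$ near $u_1$ correspond to critical points of $\phi^*(\cdot,0)$ with $|z|^3\le K^C\eps$. On this ball, definiteness gives
\[
|\nabla_z\phi^*|\ge c|z|^3-C(\eps|z|^2+\eps^3).
\]
So all these critical points satisfy $|z|\le C\eps$. By \eqref{limit} there is exactly one, and it is nondegenerate. It defines the new $u_1$, which in the even case is even by uniqueness. For $\nu\ge2$ the new $u_\nu$ is $U^*$. Thus (a) in Definition~\ref{reg} holds. Properties (b) and (d) follow from the convergence of the $u_\nu$ in $C^2$ and from $q_{n+1}\to\infty$.

The new function $\cA(\mu)$ is the critical value of $\phi^*(\cdot,\mu)$, and $m_1=-2\de_{\mu_1}\cA(0)$. So \eqref{limit} gives the assertions about the $m_\nu$, and hence (c).

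It remains to prove \eqref{newR}. Substitute $\eps W$ for $W$ in \eqref{resp}. Up to a constant we obtain
\[
\eps^2\av{\lambda(\de_\vartheta W)^2-m_1W^2}+\eps^4\mathcal B(\mu(W)),
\]
where the Taylor coefficients of $\mathcal B$ converge to those of
\[
\rho_w(\mu_1)-\rho_w(0)-\rho_w'(0)\mu_1-\tfrac43\gamma\big(\mu_2-\tfrac94\mu_1^2\big).
\]
The quadratic form is uniformly nondegenerate on the higher harmonics. So at the formal critical point their coefficients are $O(\eps^2)$, and they change the critical value by $O(\eps^6)$. Inserting $W=\sqrt I\sin\vartheta$ gives \eqref{newR}.
\end{proof}

\begin{lemma}\label{flat}
Arbitrarily close to a regular pair of size $J$, in $\R\times C^r$, there is a regular pair of size $J$ with $R_2=\dots=R_M=0$ for $\lambda=m_1$. Moreover, for this fixed $\lambda$, the derivative of $(m_1,\dots,m_J,R_2,\dots,R_M)$ with respect to $f$ is surjective.
\end{lemma}

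\begin{proof}
First we arrange that $\gamma\neq0$ and $R_2\neq0$. The derivatives of $\gamma$ and $R_2$ in the direction $u^{2l+1}$ are $\frac1{32}$ and $-\frac3{32}$ times $(8l^3+O(l^2))\av{u_1^{2l-2}}$. To see this, use the symmetry of $H^{-1}$ to let it act on fixed smooth functions. Both derivatives are nonzero for large $l$, so a small perturbation suffices.

Next apply Lemma~\ref{gadget} with $n=1$ and $p=R_2(|z|^2+2bI\Re z)$. For $I=0$ we have $\phi_4+p=R_2(|z|^4+|z|^2)$, so the hypotheses hold. The coefficient of $I^2$ in $\rho$ is $(1-b^2)R_2$. Thus $R_2$ can be replaced, with arbitrary precision, by any number of the opposite sign, while $\gamma$ changes arbitrarily little. After at most two such steps, $R_2$ is as close to $\gamma$ as we wish. This means that $\kappa/\gamma$ is as small as we wish.

Finally, take $n$, $a_i$, $b_i$ and $w^*$ from Lemma~\ref{cone}. They depend only on $M$. For $w$ near $w^*$ put
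\[
p_w(z,I):=\gamma\sum_{i=1}^n\Big(w_i^{1/2}|z_i|^2+w_i^{3/4}(a_i+b_iI)\Re z_i\Big).
\]
If $\kappa=0$, then $(\phi_4+p_w)/\gamma$ is uniformly convex in $z$, and
\[
\rho_w(I)=\gamma\Big(I^2+\sum w_i\Psi(a_i+b_iI)\Big).
\]
The Taylor coefficients of orders $2,\dots,M$ of this function vanish at $w^*$ and have a surjective derivative in $w$.

For small $\kappa/\gamma$ the quartic form remains definite, so the critical points stay bounded. Hence the hypotheses of Lemma~\ref{gadget} persist, and so does the zero with surjective derivative. By \eqref{newR} and Brouwer's degree, the new coefficients $R_2,\dots,R_M$, taken with $\lambda=m_1$ and $s=0$, have a common zero $w$ near it. After rescaling, the derivative of $(m_\nu,R_l)$ in $(s,w)$ tends to a surjective block triangular matrix.
\end{proof}

\subsection{Proof of Lemma \ref{kill}}

Let $(\om_0,f_0)$ be the pair from Lemma~\ref{flat}. Choose the family $f_\theta$ so that
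\[
\theta\mapsto(m_1,\dots,m_J,R_2,\dots,R_M)
\]
is a local diffeomorphism. We use the construction of Section~\ref{near} with $n=1$ and $\beta_1=0$, and we write $k,j,N$ for $k_1,j_1,N_1$.

By Lemma~\ref{taylor}(ii), uniformly in $\theta$, we have $d_1\to\lambda-m_1$ and $\tilde m_\nu\to m_\nu$, and the coefficient of $|z|^{2l}$ in $\phi$ tends to $R_l$. By Brouwer's degree there is $\theta\to0$ such that the coefficients of $|z|^2,\dots,|z|^{2M}$ vanish and $\tilde m_\nu\in\frac{2\om}N(\Z+\frac12)$ for $\nu\ge2$. In particular, the data are tuned.

With $t_*$ and $\Omega$ as in the proof of Lemma~\ref{control}, we add to $f_\theta$ the term
\[
g(x,u):=\delta\,a(x,u)\cos(kt_*(x,u))\sin jx,\qquad\delta:=k^{-M}.
\]
The function $a$ is supported near the leading point and independent of $K$. It will be chosen below. Since $M=r+1$, we have $g\to0$ in $C^r$.

\emph{The solutions with $\nu\ge2$ persist.} The inverse of $P'HP'$ is $O(N)$ in $L^2$ and, by commutation, $O(N^5)$ in $H^4$. On the other hand $\|g\|_{C^6}=O(k^{-5})$. So the construction of $U^*$ and the proof of Lemma~\ref{loc} apply with the present $\delta$. They give a nondegenerate critical point near $u_\nu$, and no other element of $\K\cap\V_\nu$ there. These critical points converge in $C^2$, and the derivatives $\de_\theta m_\nu$ converge too. Hence they satisfy (b)--(d).

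\emph{No solution remains near $u_1$.} Suppose that, along a sequence $K\to\infty$, some $u\in\K\cap\V_1$ tends to $u_1$. Let $\zeta(z)$ be its resonant part. The energy bound gives $k|z|\le C_E$, where $C_E$ depends only on $E$.

Let $h$ be the difference between $u$ and the Taylor polynomial of degree $2M$ of $U(z,0)$. Then \eqref{err} holds with $|z|^{2M+1}=o(\delta)$ in place of $|z|^4$. As before, \eqref{star} with $i=0$ gives $\|h\|\le C/k$ and $\|h\|_\infty\le Ck^{-1/3}$. Then \eqref{star} with $i=1$ gives $\|\Lambda h\|\le CN\delta$.

Consider the resonant component of the equation. All terms of $\phi(z,0)$ of degrees $1,\dots,2M+1$ are negligible, so the Taylor polynomial contributes $o(\delta)$. By \eqref{coupl}, the function $h$ contributes $O(k^{-1/3}N\delta)=o(\delta)$. Hence
\[
\av{g(x,u)\cos kt\sin jx}=o(\delta).
\]
Here $u$ may be replaced by $u^0+\zeta$, because $\|u-u^0-\zeta\|=o(1/k)$ and $|g'|\le Ck\delta$.

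Pass to a subsequence with $kz\to z_\infty$. On $\Omega$ we have
\[
kt_*(x,u^0+\zeta)=kt+k\zeta/\de_tu^0+o(1).
\]
In the even case the mirror image of $\Omega$ makes the same contribution as $\Omega$. The other pieces contribute $o(\delta)$: by \eqref{slow}, none of the phases $t_*(x,u^0)+lt$, $l\in\Z$, is stationary in $t$ there. Averaging over the fast variables $kt$ and $jx$, we obtain
\begin{equation}\label{contra}
\int_\Omega a(x,u_1)\,B(1/\de_tu_1)\,dt\,dx=0,
\end{equation}
where
\[
B(s):=\Big\langle\cos\big(\vartheta+2s\Re(z_\infty e^{i\vartheta})\sin\vartheta'\big)\cos\vartheta\,\sin^2\vartheta'\Big\rangle .
\]

The function $B$ is entire, and $B(0)=1/4$. Take a disc centred at zero which contains the values of $1/\de_tu_1$ on $\bar\Omega$. For $|z_\infty|\le C_E$ the functions $B$ form a bounded set in the Hardy--Hilbert space of this disc.

As $a$ varies, the left-hand sides of \eqref{contra} form a linear space of bounded functionals on this Hilbert space. It is dense in the dual, since a function annihilated by all of them vanishes on an interval. So $a$ can be chosen in advance such that the left-hand side of \eqref{contra} differs from $B(0)$ by at most $1/8$ whenever $|z_\infty|\le C_E$. This contradicts \eqref{contra}.

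Thus $(\om,f_\theta+g)$ is regular of size $J-1$ for large $K$.\qed

\subsection{Proof of Theorem \ref{main}}

For each class $\K$, the set of pairs $(\om,f)$ with $\K(\om,f)\ne\emptyset$ is closed. By Lemmas \ref{dense} and \ref{kill}, every nonempty open set contains a regular pair of size zero, and $\K$ is empty there. So this closed set is nowhere dense.

There are countably many classes. Hence the pairs for which \eqref{eq} has a finite energy solution of minimal period $2\pi/\om$ form a meagre subset of $(0,\infty)\times\F$. By the Kuratowski--Ulam theorem, for all $f$ in a residual set the minimal periods form a meagre set. The set of their integer multiples is meagre as well. This proves (i). Assertion (ii) follows, because a meagre set contains no nondegenerate interval.\qed

\section{Appendix}

For $a\in\R$ put
\[
\Psi(a):=\min_{z\in\C}\big(|z|^4+|z|^2+a\Re z\big).
\]

\begin{lemma}\label{cone}
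For every $M\ge2$ there are an integer $n$, real numbers $a_i,b_i$ and positive numbers $w_i^*$, $1\le i\le n$, with the following property. The affine map which sends $w\in\R^n$ to the derivatives of orders $2,\dots,M$ at $I=0$ of
\[
I^2+\sum_{i=1}^nw_i\Psi(a_i+b_iI)
\]
is surjective and vanishes at $w^*$.
\end{lemma}

\begin{proof}
The minimizer $z(a)$ is real and tends to infinity with $|a|$, and $\Psi''=-1/(12z(a)^2+2)$. So $\Psi''$ is negative, and it tends to zero at $\pm\infty$ together with all its derivatives. Consequently $\Psi^{(l)}$ takes both signs for every $l\ge3$.

Let $\mathcal C\subset\R^{M-1}$ be the convex cone generated by the vectors $(b^l\Psi^{(l)}(a))_{2\le l\le M}$, $a,b\in\R$. Let $(c_2,\dots,c_M)$ be a nonzero linear functional which is nonnegative on $\mathcal C$, and let $l$ be the largest index with $c_l\neq0$. Letting $b\to\infty$ shows that $c_l\Psi^{(l)}\ge0$ everywhere. Hence $l=2$ and $c_2<0$.

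So every such functional is positive at $e:=(-2,0,\dots,0)$. By the separation theorem, $e$ is an interior point of $\mathcal C$. Choose generators which span $\R^{M-1}$ and subtract a small positive multiple of their sum from $e$. The result still lies in $\mathcal C$. Thus $e$ is a combination, with positive coefficients $w^*_i$, of finitely many generators which span the space. This is the assertion.
\end{proof}

\end{document}
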